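# Isospectral exotic smooth structures on products of spheres and on homogeneous spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the Laplace spectrum and the homeomorphism type of a closed simply connected manifold do not determine its smooth structure. The standard manifold $S^2\times S^3\times S^8$ and an exotic copy of it carry isospectral metrics, and the same holds for products of spheres in every dimension $n\ge15$. We also construct arbitrarily large families of simply connected homogeneous spaces of positive Ricci curvature which are mutually isospectral and homeomorphic, but pairwise nondiffeomorphic. To our knowledge, these are the first simply connected isospectral manifolds which are homeomorphic but not diffeomorphic.

## Introduction

Two closed Riemannian manifolds are called *isospectral* if their Laplace operators on functions have the same eigenvalues, counted with multiplicity. Such manifolds need not be homeomorphic. If we prescribe the topology, two natural questions remain:

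- Does the spectrum of a simply connected manifold of given homeomorphism type determine its smooth structure?
- Does it do so at least for the simplest manifolds, such as products of spheres, or for the most symmetric metrics, such as homogeneous ones?

We answer both questions negatively by the following constructions.

**(A)** For all $a,b\ge1$, a metric on the standard manifold $S^8\times(S^2)^a\times(S^3)^b$ and an isospectral metric on a manifold which is homeomorphic but not diffeomorphic to it. This covers dimension $13$ and every dimension $n\ge15$.

**(B)** For every $r$, a family of $r$ mutually isospectral, simply connected, compact homogeneous Riemannian manifolds which are mutually homeomorphic and pairwise nondiffeomorphic. They have nonnegative sectional curvature and positive Ricci curvature.

We recall the earlier work closest to these results.

Isospectral manifolds with different topology go back to Vignéras [Vi] and Ikeda [Ik]; see [CL] for recent examples. As with Sunada's method [Su], the manifolds so obtained share a Riemannian cover, so these constructions give nothing in the simply connected case. The method of torus actions, introduced by Gordon [Go], led to Schueth's simply connected examples [Sch]. In its usual form it compares two manifolds by means of diffeomorphisms between them, and so cannot change the smooth structure. Sutton [St] found isospectral simply connected homogeneous spaces by a different method. An, Yu and Yu [AYY] used it to obtain pairs of dimension $26$ and higher which are not homeomorphic.

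As for exotic structures, Kreck and Stolz [KS] discovered homeomorphic homogeneous spaces which are not diffeomorphic. They distinguished them by invariants related to $\eta$-invariants. Cavenaghi, do Ó and Sperança [COS] took up the question of hearing exotic structures. They constructed exotic pairs with the same *basic* spectrum, that is, the part of the spectrum belonging to functions invariant under a group action. Our results concern the full spectrum.

Our starting point is an idea of Gordon and Schueth [GS]. They take two objects which are isospectral one torus weight at a time, place them side by side, and exchange them. The resulting spaces are isometric, but the exchange moves an additional structure without changing the spectrum. For them this structure is a potential or a conformal factor. For us it is the fibre of an associated bundle. We observe that the weight spectra of the two objects need only be *proportional*, and that this happens for the trivial circle bundle $\mathrm U(2)\to S^3$ and the nontrivial one $\mathrm{SO}(3)\to S^2$. The exchange then twists a bundle inaudibly. It remains to find twists which are trivial topologically but not smoothly.

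Section 1 contains the isospectrality principle, and Section 2 a criterion for distinguishing a manifold from a product of spheres. The examples for (A) and (B) are constructed in Sections 3 and 4, and in Section 5 we prove that they are not diffeomorphic. Section 6 gives two further applications.

## §1 A principle for constructing isospectral bundles

**1.1 Definition.** For a closed Riemannian manifold $M$ and $0<q<1$, let $Z(M)=\sum q^\lambda$, summed over the eigenvalues of $M$ with multiplicity. This function of $q$ determines the spectrum, and $Z(M\times M')=Z(M)Z(M')$.

Suppose that $S^1$ acts on $M$ by isometries. For $m\in\mathbb Z$, let $L^2(M)_m$ be the space of functions with $f(z\cdot x)=z^mf(x)$. We write $Z_m(M)$ for the corresponding sum over the eigenvalues on $L^2(M)_m$.

**1.2 Notation and Remarks.**

(i) By a *circle bundle* we mean a closed Riemannian manifold $P$ with a free isometric action of $S^1=\mathbb R/2\pi\mathbb Z$ whose generating vector field $\xi$ has length one. We give $P/S^1$ the submersion metric.

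(ii) Let $Q$ be a closed Riemannian manifold with an arbitrary isometric circle action. Put
$$P[Q]=(P\times Q)\big/\{(pz,x)\sim(p,zx)\}.$$
This is a bundle over $P/S^1$ with fibre $Q$, and $\xi^\perp$ induces a horizontal distribution on it. We give $P[Q]$ the *connection metric*: the fibres are isometric to $Q$, they are orthogonal to the horizontal distribution, and the projection is a Riemannian submersion.

(iii) The submersion metric induced by the product metric on $P\times Q$ is also a connection metric. Its fibre is $Q$ with the metric of $(S^1\times Q)/S^1$, which does not depend on $P$. Indeed, the vectors $(v,0)$ with $v\perp\xi$ are orthogonal to the preimages $pS^1\times Q$ of the fibres.

**1.3 Theorem.** *Let $P_1,P_2$ be circle bundles. Suppose that there is a function $\psi(q)$ such that*
$$Z_m(P_1)=\psi\,Z_m(P_2)\quad\text{for all }m\in\mathbb Z.\tag{$*$}$$
*Then for any $Q,Q'$ as in 1.2(ii), the manifolds $P_1[Q]\times P_2[Q']$ and $P_2[Q]\times P_1[Q']$ are isospectral.*

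*Proof.* Let $P$ be a circle bundle. Functions $f$ on $P[Q]$ correspond to functions $F$ on $P\times Q$ with $F(pz,x)=F(p,zx)$. These form the Hilbert sum $\bigoplus_m L^2(P)_m\otimes L^2(Q)_m$. By the definition of the metric,
$$\int_{P[Q]}|f|^2=\frac1{2\pi}\int_{P\times Q}|F|^2,\qquad
\int_{P[Q]}|df|^2=\frac1{2\pi}\int_{P\times Q}\bigl(|d_PF|^2-|\xi F|^2+|d_QF|^2\bigr).$$
On the $m$-th summand, the Laplacian of $P[Q]$ is therefore $\Delta_P-m^2+\Delta_Q$. Hence
$$Z(P[Q])=\sum_m q^{-m^2}Z_m(P)Z_m(Q).$$
By $(*)$ we get $Z(P_1[Q])=\psi Z(P_2[Q])$, and likewise for $Q'$. Thus both products have $Z=\psi\,Z(P_2[Q])\,Z(P_2[Q'])$. ∎

**1.4 Notation.** Give $\mathrm U(2)$ the bi-invariant metric $-\operatorname{tr}(XY)$, and $\mathrm{SO}(3)$ the bi-invariant metric $-\frac12\operatorname{tr}(XY)$. Let $S^1$ act on the right through the subgroups $\{\operatorname{diag}(z,1)\}$ and $\mathrm{SO}(2)$, respectively. Both groups are then circle bundles in the sense of 1.2(i). The first has base $S^3$ and is trivial, since $\mathrm{SU}(2)$ is a section. The second has base $S^2$ and Euler number $\pm2$.

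**1.5 Proposition.** *The bundles $P_1=\mathrm U(2)$ and $P_2=\mathrm{SO}(3)$ satisfy $(*)$ with $\psi=\sum_{k\ge0}q^{k(k+1)}$.*

*Proof.* For $k\in\mathbb Z$ put $w_k=q^{k(k+1)}$, and let $A_m=\sum_{k\ge m}(k+\frac12)w_k$. The involution $k\mapsto-1-k$ preserves $w_k$ and changes the sign of $k+\frac12$. Therefore
$$\sum_{k\in\mathbb Z}w_k=2\psi,\qquad \sum_{k<m}(k+\tfrac12)w_k=-A_m,\qquad A_m=A_{|m|}.$$

We apply the Peter–Weyl theorem. The irreducible representation of $\mathrm{SO}(3)$ of dimension $2l+1$ has Casimir eigenvalue $l(l+1)$ and contains each weight $m$ with $|m|\le l$ once. Thus $Z_m(\mathrm{SO}(3))=2A_m$.

The irreducible representation of $\mathrm U(2)$ with highest weight $\lambda_1\ge\lambda_2$ has dimension $\lambda_1-\lambda_2+1$ and Casimir eigenvalue $\lambda_1(\lambda_1+1)+\lambda_2(\lambda_2-1)$. Our circle acts on it with the weights $\lambda_2,\dots,\lambda_1$, each occurring once. With $a=\lambda_1$ and $b=\lambda_2-1$ we obtain
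$$Z_m(\mathrm U(2))=\sum_{b<m\le a}\bigl((a+\tfrac12)-(b+\tfrac12)\bigr)w_aw_b
=A_m\sum_{b<m}w_b+A_m\sum_{a\ge m}w_a=2\psi A_m.\qquad∎$$

This cancellation is a discrete relative of the splitting of unitary random matrix ensembles into even and odd parts; compare [EL].

**1.6 Corollary.** *Let $Q$ be a closed Riemannian manifold with an isometric circle action. Then*
$$M(Q):=\mathrm U(2)[Q]\times\mathrm{SO}(3)/S^1\quad\text{and}\quad M'(Q):=\mathrm{SO}(3)[Q]\times\mathrm U(2)/S^1$$
*are isospectral. As smooth manifolds,*
$$M(Q)=(S^2\times Q)\times S^3,\qquad M'(Q)=\mathrm{SO}(3)[Q]\times S^3.$$
*Both are simply connected if $Q$ is.*

*Proof.* Take $Q'$ to be a point in Theorem 1.3, and use 1.4 and 1.5. ∎

## §2 A nondiffeomorphism principle

We identify the stable stem $\pi_j^s$ with the bordism group of stably framed $j$-manifolds.

**2.1 Facts** (Toda [To, Ch. XIII]).

(i) If $i,j>0$ and $i+j=10$, then every product in $\pi_i^s\cdot\pi_j^s$ has order prime to $3$.

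(ii) Every element in the image of $\pi_{14}(S^4)\to\pi_{10}^s$ has order prime to $3$.

Indeed, below stem $10$ the $3$-torsion is generated by $\alpha_1\in\pi_3^s$ and $\alpha_2\in\pi_7^s$, and $\alpha_1\alpha_2=0$. For (ii), the Hopf fibration gives $\pi_{14}(S^4)\cong\pi_{13}(S^3)\oplus\pi_{14}(S^7)$. The $3$-components of both summands stabilize to multiples of $\alpha_1\alpha_2$.

**2.2 Proposition.** *Let $\Pi$ be a product of standard spheres, with an arbitrary stable framing. Let $Y$ be a product of spheres of dimensions $2$ and $3$, with $\dim\Pi-\dim Y=10$. Then for every smooth map $h:\Pi\to Y$, the class in $\pi_{10}^s$ of a regular fibre of $h$ has order prime to $3$.*

*Proof.* Write $\Pi=S^{n_1}\times\dots\times S^{n_r}$. For a nonempty set $I\subset\{1,\dots,r\}$, let $S^I$ be the smash product of the corresponding factors and $p_I:\Pi\to S^I$ the projection. The suspensions of the $p_I$ add up to a homotopy equivalence
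$$\Sigma\Pi\simeq\bigvee_I\Sigma S^I.\tag{1}$$
The stable cohomotopy ring $\pi^*(\Pi)$ is thus a free $\pi_*^s$-module. A basis consists of $1$ and the classes $x_I=\prod_{i\in I}x_i$ of the $p_I$, and $x_i^2=0$.

The components of $h$ define classes $h_1,\dots,h_k\in\pi^*(\Pi)$. The given framing differs from the product of the bounding framings by a map $g:\Pi\to\mathrm O$. Changing a sign if necessary, we may assume that $g$ is a based map into $\mathrm{SO}$. It defines a unit $J(g)\in\pi^0(\Pi)$. By the Pontryagin–Thom construction, the class of the fibre is, up to sign, the coefficient of $x_1\cdots x_r$ in
$$J(g)\,h_1\cdots h_k.\tag{2}$$
(The opposite convention replaces $g$ by $g^{-1}$, which is immaterial.)

Let $R\subset\pi_*^s$ be the graded subgroup which equals $\pi_j^s$ for $j\ne10$ and consists of the elements of order prime to $3$ for $j=10$. By 2.1(i), $R$ is a subring. Hence the $R$-span $\mathcal R$ of $1$ and the $x_I$ is a subring of $\pi^*(\Pi)$. It suffices to show that each factor of (2) lies in $\mathcal R$.

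The suspension of $h_i$ takes values in $S^3$ or $S^4$. By (1), the coefficients of $h_i$ are stabilizations of homotopy classes of that sphere. They lie in $R$ by 2.1(ii).

Since $\mathrm{SO}$ is a loop space, (1) also shows that $g$ is homotopic to a pointwise product of maps $g_I\circ p_I$ with $g_I:S^I\to\mathrm{SO}$. Thus $J(g)=\prod_I(1\pm J[g_I]\,x_I)$, where $J[g_I]$ is the image of $g_I$ under the classical $J$-homomorphism. Since $\pi_{10}(\mathrm{SO})=0$, each of these factors lies in $\mathcal R$. ∎

## §3 Examples I: Products of spheres

**3.1 The Milnor pairing.** Let $\alpha:\mathbb R^k\to\mathrm{SO}(l)$ and $\beta:\mathbb R^l\to\mathrm{SO}(k)$ be smooth maps with compact support, that is, equal to the identity matrix outside a compact set. Let $f_{\alpha,\beta}$ be the commutator of the diffeomorphisms
$$(x,y)\mapsto(x,\alpha(x)y),\qquad(x,y)\mapsto(\beta(y)x,y)$$
of $\mathbb R^k\times\mathbb R^l$. Both preserve $|x|$ and $|y|$, so $f_{\alpha,\beta}$ has compact support and extends to $S^{k+l}$. Gluing two discs by it yields an element $\sigma(\alpha,\beta)$ of the group $\Theta_{k+l+1}$ of homotopy spheres. This defines a bilinear pairing
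$$\sigma:\pi_k(\mathrm{SO}(l))\otimes\pi_l(\mathrm{SO}(k))\to\Theta_{k+l+1},$$
which agrees up to sign with Milnor's plumbing pairing; see [Mi1], [La].

**3.2 Theorem** (Frank [Fr]; see also [Sz] and [Sp, Theorem 1 and §3]). *For generators $\alpha$ of $\pi_6(\mathrm{SO}(3))\cong\mathbb Z/12$ and $\beta$ of $\pi_3(\mathrm{SO}(6))\cong\mathbb Z$, the element $\sigma(\alpha,\beta)\in\Theta_{10}\cong\mathbb Z/6$ has order divisible by $3$.*

**3.3 A circle action on $S^8$.** The use of equivariant plumbing data to produce circle actions on homotopy spheres is classical; see Schultz [Sz].

Let $\eta:S^3\to\mathbb{CP}^1=S^2$ be the Hopf map. Choose a smooth nonincreasing function $\theta$ on $[0,\infty)$ which equals $2\pi$ near $0$ and vanishes on $[1,\infty)$. For $w\in\mathbb C^2$, let $a_0(w)\in\mathrm{SO}(3)$ be the rotation by the angle $\theta(|w|)$ about the axis $\eta(w/|w|)$. Let $b_0:\mathbb R^3\to\mathrm{SU}(2)\subset\mathrm{SO}(4)$ be a smooth compactly supported map of degree one. Denote the pointwise squares of these maps by
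$$a=a_0^2,\qquad b=b_0^2.$$

Let $S^1$ act on $\mathbb R^7=\mathbb C^2\times\mathbb R^3$ and on $D^8\subset\mathbb C^2\times\mathbb R^4$ by scalar multiplication on $\mathbb C^2$. The map $a$ is invariant, and the values of $b$ commute with scalars. Hence $f_{a,b}$ is an equivariant diffeomorphism of $S^7=\mathbb R^7\cup\{\infty\}$, and
$$Q=D^8\cup_{f_{a,b}}D^8$$
carries a smooth circle action. We fix any invariant metric on $Q$.

Since $\pi_4(\mathrm{SO}(3))=\mathbb Z/2$, the map $a$ is null-homotopic through compactly supported maps. So $f_{a,b}$ is isotopic to the identity, and $Q$ is diffeomorphic to the standard sphere $S^8$.

**3.4 Notation.** Let $W=\mathrm{SO}(3)\times_{S^1}\mathbb C^2$. This bundle over $S^2$ is the sum of two copies of a complex line bundle, so $w_2(W)=0$. It is therefore trivial as an oriented Euclidean bundle. We fix a trivialization $W\cong S^2\times\mathbb R^4$ which is the identity over the base point $s_0$.

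The maps $a$ and $b$ make sense on each fibre of $W$. In the trivialization they become compactly supported families
$$\hat a:S^2\times\mathbb R^4\to\mathrm{SO}(3),\qquad\hat b:S^2\times\mathbb R^3\to\mathrm{SO}(4).$$
Defining $\hat a_0,\hat b_0$ in the same way, we have $\hat a=\hat a_0^2$ and $\hat b=\hat b_0^2$.

For a connected Lie group $G$, the homotopy classes of compactly supported maps $S^2\times\mathbb R^k\to G$ form the group $\pi_k(G)\oplus\pi_{k+2}(G)$ under pointwise multiplication. The first summand is represented by families independent of $s\in S^2$. The second is represented by families supported in $(S^2\setminus\{s_0\})\times\mathbb R^k=\mathbb R^{k+2}$.

**3.5 Lemma.** *The component of $\hat a_0$ in $\pi_6(\mathrm{SO}(3))$ has order divisible by $3$.*

*Proof.* Lift $\hat a_0$ to a map $\varphi:D(W)/S(W)\to S^3$, where $D(W)$ and $S(W)$ are the disc and sphere bundles. Define $\rho:S(W)\to\mathbb{CP}^1$ by $\rho[g,w]=\eta(w)$. By the definition of $a_0$, up to homotopy $\varphi$ first collapses the zero section and then applies the suspension of $\rho$.

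Put $C=D(W)\cup_\rho\mathbb{CP}^1$. Up to sign, $\varphi$ is then the connecting map $C/\mathbb{CP}^1\to\Sigma\mathbb{CP}^1$. Its mapping cone is therefore homotopy equivalent to $\Sigma C$.

If we use the Hopf bundle in place of $\mathrm{SO}(3)\to S^2$, the space $C$ becomes $\mathbb{CP}^3$. Since $\mathrm{SO}(3)$ is the pullback of the Hopf bundle by a map of degree $\pm2$, we obtain a map $C\to\mathbb{CP}^3$ of degree $\pm2$ on the top cell. Hence some $y\in H^2(C;\mathbb Z/3)$ satisfies $\mathcal P^1y=y^3\ne0$. The Steenrod operation $\mathcal P^1$ is thus nonzero on $H^3$ of the mapping cone of $\varphi$.

Suppose that the lemma were false. Then $4\varphi=0$ in $\pi_4(S^3)\oplus\pi_6(S^3)=\mathbb Z/2\oplus\mathbb Z/12$. But $4\varphi$ is the composition of $\varphi$ with a self-map of $D(W)/S(W)\simeq S^4\vee S^6$ which is an isomorphism in mod $3$ cohomology. So the mapping cone of $\varphi$ would have the same Steenrod operations as $S^3\vee S^5\vee S^7$, a contradiction. ∎

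**3.6 Theorem.** *For the action in 3.3, $\mathrm{SO}(3)[Q]$ is diffeomorphic to $(S^2\times S^8)\#\Sigma^{10}$, where $\Sigma^{10}\in\Theta_{10}$ has order $3$.*

*Proof.* In the trivialization of 3.4, $\mathrm{SO}(3)[Q]$ consists of two copies of $S^2\times D^8$, glued by
$$(s,v)\mapsto\bigl(s,\ f_{\hat a(s,\cdot),\,\hat b(s,\cdot)}(v)\bigr).\tag{3}$$
Smooth compactly supported homotopies of $\hat a$ and $\hat b$ change (3) by an isotopy.

Both families are squares, and the groups $\pi_5(\mathrm{SO}(4))=(\mathbb Z/2)^2$ and $\pi_4(\mathrm{SO}(3))=\mathbb Z/2$ have exponent two. We may therefore assume that $\hat b(s,\cdot)=b$ for all $s$, and that $\hat a$ is a compactly supported map
$$\alpha:\mathbb R^6=(S^2\setminus\{s_0\})\times\mathbb R^4\to\mathrm{SO}(3).$$
By Lemma 3.5, the class of $\alpha$ is $j$ times a generator, with $j$ prime to $3$.

Now (3) has compact support in the chart $\mathbb R^6\times\mathbb R^3$ of $S^2\times S^7$. There it equals $f_{\alpha,\beta}$ with $\beta=I_2\oplus b:\mathbb R^3\to\mathrm{SO}(6)$. Regluing by a diffeomorphism supported in a disc amounts to a connected sum with the corresponding twisted sphere. Hence
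$$\mathrm{SO}(3)[Q]\cong(S^2\times S^8)\#\bigl(\pm\sigma(\alpha,\beta)\bigr).$$
The inclusion $\mathrm{SU}(2)\subset\mathrm{SO}(6)$ is an isomorphism on $\pi_3$, so $\beta$ is twice a generator. By bilinearity, $\sigma(\alpha,\beta)$ is $2j$ times an element as in Theorem 3.2. It therefore has order $3$. ∎

**3.7 Examples.** Put $X=(S^2\times S^8)\#\Sigma^{10}$, which is homeomorphic to $S^2\times S^8$. By Corollary 1.6 and Theorem 3.6, the manifolds $S^2\times S^8\times S^3$ and $X\times S^3$ carry isospectral metrics. Multiplying both by round spheres, we obtain isospectral metrics on the homeomorphic manifolds
$$S^2\times S^8\times Y\quad\text{and}\quad X\times Y,$$
where $Y$ is any product of $2$-spheres and $3$-spheres with at least one factor $S^3$. In 5.1 we show that they are not diffeomorphic.

## §4 Examples II: Homogeneous spaces

The examples in this section rest on Milnor's observation [Mi2] that $7$-torsion in the second Pontryagin class need not be a topological invariant. We use two classical results.

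**4.1 Facts.**

(i) ([Wi], [Br]) The map $\pi_8(B\mathrm O)=\mathbb Z\to\pi_8(B\mathrm{PL})=\mathbb Z\oplus\mathbb Z/4$ is injective with cokernel $\mathbb Z/28$. In particular, the image of a generator is divisible by $7$.

(ii) (Mazur's stable equivalence theorem [Ma], in the piecewise linear form given by the classification of stable thickenings [Wa, §5].) Let $h:A\to A'$ be a homotopy equivalence of closed simply connected smooth $n$-manifolds. Let $E\to A$ and $E'\to A'$ be real vector bundles of the same rank $\ge n+3$. Suppose that $TA\oplus E$ and $h^*(TA'\oplus E')$ define the same element of $[A,B\mathrm{PL}]$. Then the disc bundles of $E$ and $E'$ have PL homeomorphic total spaces, and hence so do the sphere bundles.

**4.2 Notation.** Fix $j\ge1$, and put $k=7^j$ and $d=7^{2j-1}$, so that $k^2=7d$.

Let $B=S^2\times\mathbb{CP}^3$. Let $L$ and $H$ be the complex line bundles on $B$ associated with $\mathrm{SO}(3)\to S^2$ and $S^7\to\mathbb{CP}^3$. We write $c_1(L)=2u$ and $c_1(H)=x$, so that $H^*(B)=\mathbb Z[u,x]/(u^2,x^4)$. Powers of line bundles are tensor powers, and multiples are Whitney sums.

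Let $F\to B$ be the sphere bundle of $2H^k$. It is a simply connected $11$-manifold, and the Euler class of the bundle is $k^2x^2$. By the Gysin sequence,
$$H^8(F)\cong\mathbb Z/k^2,\quad\text{generated by }ux^3.\tag{4}$$
Let $c:B\to S^8$ be a map of degree one, and $c_F:F\to S^8$ its composition with the projection.

We choose an integer $N\ge6$, prime to $7$, such that:

(a) $N$ annihilates the group of stable spherical fibrations over $B$;

(b) $Nk^2\,[c_F]=0$ in the cohomotopy group $[F,S^8]$.

This is possible because the groups $\pi_i^s$ with $0<i<11$ are finite and have no $7$-torsion. Thus the group in (a) is finite of order prime to $7$. The group in (b) is finitely generated and lies in the stable range, and after localization at $7$ it is isomorphic to (4).

**4.3 The manifolds.** Let two circles act by scalar multiplication on the product of round unit spheres
$$S=S^7\times S^3\times S^{2N-1}\times S^{2dN-1},$$
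the first with weights $(1,k,1,2)$ and the second with weights $(0,0,-2d,1)$. The first circle acts freely. Its quotient $Q_j$ is simply connected and carries an action of the second circle. Put
$$M_j=M(Q_j),\qquad M_j'=M'(Q_j),$$
using the submersion metrics of 1.2(iii).

To describe these manifolds, consider the following bundles over $B$:
$$V_1=NH,\qquad V_2=dN\,H^2,\qquad V_1'=V_1\otimes L^{-2d},\qquad V_2'=V_2\otimes L.$$
Pull them back to $F$. Directly from the weights, we obtain the fibre products
$$S^2\times Q_j=S(V_1)\times_FS(V_2),\qquad \mathrm{SO}(3)[Q_j]=S(V_1')\times_FS(V_2').\tag{5}$$

**4.4 Lemma.** *The virtual real bundle $\zeta=V_1'+V_2'-V_1-V_2$ has trivial image in $[F,B\mathrm{PL}]$.*

*Proof.* We first compute on $B$. Let $\mathfrak r:K(B)\to KO(B)$ be realification. Since $(L-1)^2=0$, we have $L^n-1=n(L-1)$ for all integers $n$. Hence
$$\zeta=dN\,\mathfrak r\bigl((L-1)(H^2-2H)\bigr).$$

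Since $(H-1)^4=0$,
$$(H-1)^3=(H-1)^3H^{-1}=H^2-3H+3-H^{-1}.$$
Moreover $\mathfrak r(L-1)=0$, because $L$ has even degree on $S^2$. Complex conjugation gives $\mathfrak r((L-1)H^{-1})=-\mathfrak r((L-1)H)$. Together these identities yield
$$\zeta=dN\,\mathfrak r\bigl((L-1)(H-1)^3\bigr).$$

The class $(L-1)(H-1)^3$ has Chern character $2ux^3$. As $K(B)$ is torsion free, this class is pulled back from $\tilde K(S^8)$ by $c$. Thus $\zeta=dN\,c^*\gamma$ for some $\gamma\in\pi_8(B\mathrm O)$.

By 4.1(i), the image of $\gamma$ in $\pi_8(B\mathrm{PL})$ has the form $7\gamma'$. The image of $\zeta$ in $[F,B\mathrm{PL}]$ is therefore $Nk^2\,c_F^*\gamma'$. This vanishes by 4.2(b). ∎

**4.5 Theorem.** *The manifolds $M_j$ and $M_j'$ are isospectral, simply connected and homeomorphic. They are homogeneous, with nonnegative sectional curvature and positive Ricci curvature.*

*Proof.* Isospectrality and simple connectivity follow from Corollary 1.6 and 1.2(iii).

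*Homeomorphism.* The class $V_1'-V_1$ is $N$ times a virtual bundle of rank zero on $B$. By 4.2(a), and since $2N\ge\dim B+4$, the sphere bundles of $V_1$ and $V_1'$ are fibre homotopy equivalent. Let $A$ and $A'$ be their total spaces over $F$, and let $h:A\to A'$ be a homotopy equivalence over $F$.

Omitting pullbacks from the notation, we have stably
$$TA=TF+V_1,\qquad TA'=TF+V_1'.$$
So $h^*(TA'+V_2')-(TA+V_2)=\zeta$, which is PL trivial by Lemma 4.4. The real rank of $V_2$ is $2dN\ge14N\ge2N+13=\dim A+3$. By 4.1(ii) and (5), the manifolds $S^2\times Q_j$ and $\mathrm{SO}(3)[Q_j]$ are homeomorphic. Hence so are $M_j$ and $M_j'$.

*Homogeneity.* Each Riemannian factor of $M_j$ or $M_j'$ in 1.6 has the form $(G\times S)/T^2$ or $G/S^1$, with $G=\mathrm U(2)$ or $\mathrm{SO}(3)$. The left translations of $G$ and the unitary groups of the four spheres commute with the torus. They act transitively on the quotient by isometries.

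*Curvature.* By O'Neill's formula, the sectional curvature of a plane in the quotient is at least that of its horizontal lift. In particular it is nonnegative.

Locally, the total space is a product of factors of constant positive curvature and dimension at least $3$, together with the centre of $\mathrm U(2)$ when $G=\mathrm U(2)$. The vertical space projects to a subspace of dimension at most one in each factor. Let $v\ne0$ be horizontal. The central direction is not horizontal, so $v$ has a nonzero component $v_i$ in some positively curved factor. In that factor choose $w\ne0$ orthogonal to $v_i$ and to the projection of the vertical space. Then $w$ is horizontal, and the plane spanned by $v$ and $w$ has positive curvature. Hence $\operatorname{Ric}(v,v)>0$ in the quotient. ∎

**4.6 Examples.** Given $r$, put
$$\mathcal M_0=M_1\times\dots\times M_r.$$
For $1\le j\le r$, let $\mathcal M_j$ be obtained from $\mathcal M_0$ by replacing the factor $M_j$ with $M_j'$. By Theorem 4.5, the manifolds $\mathcal M_0,\dots,\mathcal M_r$ are mutually isospectral and homeomorphic. They are simply connected and homogeneous, and have the curvature properties stated in (B). In 5.2 we show that no two of them are diffeomorphic.

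## §5 Non-triviality of the examples

**5.1 Theorem.** *The manifold $X\times Y$ of 3.7 is not diffeomorphic to any product of standard spheres.*

*Proof.* By Kervaire and Milnor [KM], $\Sigma^{10}$ admits a stable framing, and $\Theta_{10}/bP_{11}$ injects into $\pi_{10}^s/\operatorname{im}J$. Here $bP_{11}=0$ and $\operatorname{im}J=0$. So the framed manifold $\Sigma^{10}$ represents an element of order $3$ in $\pi_{10}^s$.

Take the framed connected sum with $S^2\times S^8$, equipped with a bounding framing. This gives a stable framing of $X$ representing the same element. Give $X\times Y$ a product framing. The fibres of the projection $X\times Y\to Y$ then have order $3$ in $\pi_{10}^s$. By Proposition 2.2, this cannot happen on a product of standard spheres. ∎

This completes the proof of (A).

**5.2 Theorem.** *The manifolds $\mathcal M_0,\dots,\mathcal M_r$ of 4.6 are pairwise nondiffeomorphic.*

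*Proof.* We use cohomology with coefficients in the integers localized at $7$. The characteristic class $s=p_1^2-2p_2$ is then additive for Whitney sums. On a complex line bundle it equals $c_1^4$.

By (5), the stable tangent bundle of $S^2\times Q_j$ is pulled back from $\mathbb{CP}^3$. Hence $s(M_j)=0$ for all $j$, and $s(\mathcal M_0)=0$.

Let $X_j=\mathrm{SO}(3)[Q_j]$. Its stable tangent bundle is the sum of $V_1'$, $V_2'$ and a bundle pulled back from $\mathbb{CP}^3$. Therefore
$$s(X_j)=N(x-4du)^4+dN(2x+2u)^4=48\,dN\,ux^3.$$
The fibre of $X_j\to F$ is a product of spheres of dimension at least $11$. By (4), it follows that $H^8(X_j)\cong\mathbb Z/7^{2j}$, generated by $ux^3$. Since $48N$ is prime to $7$, the class $s(X_j)$ is divisible by $7^{2j-1}$ but not by $7^{2j}$.

By additivity, $s(\mathcal M_j)$ is the pullback of $s(X_j)$ under the projection $\mathcal M_j\to X_j$. This projection has a section. So $s(\mathcal M_j)$ is nonzero, and the highest power of $7$ dividing it is $7^{2j-1}$. These properties are diffeomorphism invariants, and they distinguish all the $\mathcal M_j$. ∎

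This completes the proof of (B).

## §6 Other types of examples

Corollary 1.6 applies to every circle action, so it can also be used to change coarser invariants than the smooth structure.

**6.1 Example.** Let $S^1$ act on $Q=\mathbb{CP}^2$ with weights $(1,0,0)$. Then $\mathrm{SO}(3)[Q]$ is a projective bundle over $S^2$ with cohomology ring $\mathbb Z[u,h]/(u^2,\,h^3-2uh^2)$. In this ring
$$(mh+nu)^3=m^2(2m+3n)\,uh^2.$$
The classes with cube zero therefore generate a subgroup of index $3$ in $H^2(M'(Q))$. For $M(Q)=S^2\times\mathbb{CP}^2\times S^3$ they generate all of $H^2$. We obtain isospectral simply connected manifolds of dimension $9$ which are not homotopy equivalent. The examples in [AYY] begin in dimension $26$.

**6.2 Example.** Let $Q=(S^3\times S^{2N-1})/S^1$ with weights $(1,1)$, and let the remaining circle act with weights $(0,1)$. Over $S^2\times\mathbb{CP}^1$, with notation as in 4.2,
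$$S^2\times Q=S(NH),\qquad\mathrm{SO}(3)[Q]=S(NH\otimes L).$$
Choose $N\ge4$ so that it annihilates the finite group of stable spherical fibrations over this base. Then the two manifolds are homotopy equivalent. Their first rational Pontryagin classes are $0$ and $4Nux\ne0$. By Novikov's theorem on the topological invariance of these classes [No], $M(Q)$ and $M'(Q)$ are not homeomorphic. Thus isospectral simply connected homogeneous spaces can also be homotopy equivalent without being homeomorphic.

**6.3 Remark.** Our results concern the Laplacian on functions, and all our examples have a factor $S^3$. The method does not decide whether an exotic sphere can be isospectral to a standard sphere with some metric.
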